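\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Permutable entire functions]{Permutable entire functions, finite order and bounded wandering domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that permutable transcendental entire functions $f$ and~$g$ have the same Julia set. We prove this when neither function has an unbounded fast escaping wandering domain. We also prove it, with no assumption on wandering domains, when $f$ and $g$ have finite order or are finite compositions of functions of finite order. The general case remains open.
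\end{abstract}

\maketitle

\section{Introduction}

The iterates $f^n$ of a transcendental entire function $f$ divide the plane into two parts. The \emph{Fatou set} $F(f)$ is the largest open set on which they form a normal family, and the \emph{Julia set} $J(f)$ consists of the remaining points. Repelling periodic points are dense in $J(f)$ \cite{Ba68}. A component of $F(f)$ whose forward images lie in pairwise different components is a \emph{wandering domain}. We refer to \cite{Be} for the basic theory.

Functions $f$ and $g$ with $f\circ g=g\circ f$ are called \emph{permutable}. Fatou \cite{Fa} and Julia \cite{Ju} proved that permutable rational maps of degree at least two have the same Julia set, and Baker \cite{Ba84} asked whether this is true of transcendental entire functions. By Montel's theorem and symmetry, it would be enough to prove that $g(F(f))\subset F(f)$.

Baker did so when no subsequence of $(f^n)$ tends to $\infty$ in a Fatou component. Langley \cite{La} proved that $J(f)=J(g)$ if $f$ and $g$ have finite order and no wandering domains, and Ng \cite{Ng} treated a large class of functions $f$ with restricted factorizations and critical points. The most general results use the \emph{fast escaping set} $A(f)$, whose definition we recall in Section~\ref{background}. A Fatou component that meets $A(f)$ is a wandering domain contained in $A(f)$, and is called \emph{fast escaping}.

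\begin{theorem}[Bergweiler and Hinkkanen \cite{BH}]\label{BHthm}
Permutable transcendental entire functions without fast escaping wandering domains have the same Julia set.
\end{theorem}

\begin{theorem}[Benini, Rippon and Stallard \cite{BRS}]\label{BRSthm}
The same conclusion holds if all fast escaping wandering domains of the two functions are multiply connected.
\end{theorem}

Theorem~\ref{BRSthm} appears to be the best result of this kind so far; see the recent surveys \cite{BR,Ku}. Multiply connected wandering domains are bounded \cite{Ba84}, whereas simply connected fast escaping wandering domains can be bounded \cite{Si} or unbounded \cite{EGP}.

To state our result we need two terms. A \emph{valley} of a non-constant entire function is a curve tending to $\infty$ on which the function is bounded. An entire function $k$ is a \emph{factor} of $f$ if $f=f_2\circ k\circ f_1$, where $f_1$ and $f_2$ are entire and may be the identity.

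\begin{theorem}\label{main}
Let $f$ and $g$ be permutable transcendental entire functions. Then $J(f)=J(g)$ in each of the following cases:
\begin{enumerate}
\item[(a)] neither $f$ nor $g$ has an unbounded fast escaping wandering domain;
\item[(b)] each of $f$ and $g$ is a composition of finitely many entire functions of finite order;
\item[(c)] neither $f$ nor $g$ has a valley;
\item[(d)] at least one of $f$ and $g$ has a factor of finite order that has a valley.
\end{enumerate}
\end{theorem}

Part (a) contains Theorems~\ref{BHthm} and~\ref{BRSthm}. Part (b) settles Baker's question for functions of finite order, and so removes the hypothesis on wandering domains from Langley's theorem. Part (d) restricts only one of the two functions. It applies, for example, if $f$ has finite order and a finite asymptotic value, if $f$ omits a value, or if the sine function is a factor of $f$. We have not been able to prove the conjecture in full; the case that remains is described at the end of the paper.

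In Section~\ref{proof} we deduce Theorem~\ref{main} from a more precise statement about the fibres of $g$. For functions without valleys, this statement comes from Ritt's theorem on polynomial decompositions. For functions with a valley it comes from Wiman--Valiron theory and estimates of harmonic measure, and is proved in Section~\ref{valleys}. We finish with a corollary that confirms a conjecture made at the end of \cite{BRS}.

\section{Background on escaping points and sublevel sets}\label{background}

We write $D(a,r)$ for an open disc, $\D=D(0,1)$, and $M(r,f)=\max_{|z|=r}|f(z)|$. Let $f$ be a transcendental entire function, so that $\log M(r,f)/\log r\to\infty$ as $r\to\infty$, and let $M^n$ be the $n$th iterate of $M(r)=M(r,f)$. If $M(r)>r$ for $r\ge R$, we put
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R)\text{ for } n\ge0\},\qquad A(f)=\bigcup_{L\ge0}f^{-L}(A_R(f)).
\]
The set $A(f)$ does not depend on $R$, and $f(A_R(f))\subset A_{M(R)}(f)\subset A_R(f)$.

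\begin{theorem}[\cite{RS12}, Theorems 1.1 and 1.2]\label{RS}
The set $A_R(f)$ is non-empty, and its components are closed and unbounded. If a Fatou component $U$ meets $A(f)$, then $f^L(\ov U)\subset A_R(f)$ for some $L$.
\end{theorem}

The three parts of the next result are taken from \cite{Ba84}, \cite[Satz~7]{Ba58} and \cite{BH}, respectively; for the last, see also \cite[Proposition~3.2]{BRS}.

\begin{theorem}\label{known}
Let $f$ and $g$ be permutable transcendental entire functions. Then
\begin{enumerate}
\item[(a)] $g(J(f))\subset J(f)$;
\item[(b)] there exists $L$ such that $M(r,g)\le M^L(r)$ for large $r$;
\item[(c)] if $U$ is a Fatou component of $f$ and $g(U)$ meets $J(f)$, then $U$ is fast escaping.
\end{enumerate}
\end{theorem}

We use four classical facts.
\begin{itemize}
\item \emph{The blowing up property} \cite{Be}. If an open set $V$ meets $J(f)$, then every $z\in\C$, with at most one exception, lies in $f^n(V)$ for all large $n$.
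\item \emph{P\'olya's inequality} \cite{Po}. If $G$ and $h$ are non-constant entire functions, then there exists $c>0$ such that $M(r,G\circ h)\ge M(cM(r/2,h),G)$ for large $r$.
\item \emph{The Gross star theorem} \cite{Ne}. A branch of the inverse of an entire function that is holomorphic near a point can be continued analytically along almost every ray from that point.
\item \emph{Beurling's estimate} \cite{GM}. There is an absolute constant $\kappa>1$ with the following property. If a curve passes within $\delta$ of $\zeta$ and leaves $D(\zeta,\kappa\delta)$, then a Brownian path from $\zeta$ meets the curve before leaving this disc with probability at least $9/10$.
\end{itemize}
We identify harmonic measure with the exit distribution of Brownian motion.

We also need the following consequence of Ritt's second theorem \cite{Ri}; see \cite[Section~2]{ZM}, which includes the reduction to coprime degrees.

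\begin{theorem}\label{Ritt}
Let $P_1\circ Q_1=P_2\circ Q_2$, where all four functions are non-constant polynomials. Then there are polynomials $W$, $\tilde Q_1$ and $\tilde Q_2$ such that $Q_j=\tilde Q_j\circ W$ and, up to composition on the left with affine maps, either $\tilde Q_1$ and $\tilde Q_2$ are both Chebyshev polynomials, or one of them is $z^N$ for some $N\ge1$.
\end{theorem}

We end this section with two lemmas on sublevel sets. Part (b) of the first is a variant of the two-constants theorem of Lehto and Virtanen \cite{LV} for normal functions.

\begin{lemma}[Maps into sublevel sets]\label{sublevel}
Let $P$ be a non-constant entire function and let $a\ge0$. Let $b$ be non-constant and holomorphic in a hyperbolic domain $S$, with $|P\circ b|\le M(e^a,P)$ in $S$, and let $\zeta\in S$.
\begin{enumerate}
\item[(a)] If $|b(\zeta_0)|\le e^a$, then $|b(\zeta)|\le Ce^a$, where $C$ depends only on an upper bound for the hyperbolic distance from $\zeta_0$ to $\zeta$ in $S$.
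\item[(b)] Suppose that $S$ is bounded, that $b$ is continuous on $\ov S$, and that $|b|\le1$ on a subset of $\partial S$ of harmonic measure at least $1/3$ at $\zeta$. Then $\log|b(\zeta)|\le\frac23a+C_0$, where $C_0>0$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $P\circ b$ is open, $b(S)$ lies in a component $Y$ of $\{y:|P(y)|<M(e^a,P)\}$. This component is simply connected, by the maximum principle, and it omits a point of modulus $e^a$. Let $y_0\in Y$, let $t=\max\{a,\log|y_0|\}$, and let $\Phi:\D\to Y$ be conformal with $\Phi(0)=y_0$. By Koebe's theorem, $|\Phi'(0)|\le8e^t$.

For (a), take $y_0=b(\zeta_0)$. Apply the Schwarz--Pick lemma to $\Phi^{-1}\circ b$ and the growth theorem to $\Phi$.

For (b), take $y_0=b(\zeta)$. By Prawitz's theorem \cite{Du}, the means of $|e^{-t}\Phi|^{1/4}$ over circles about $0$ are bounded by an absolute constant. Hence $\log^+(e^{-t}|y|)$ has a harmonic majorant $q$ in $Y$ with $q(y_0)\le C'$, an absolute constant. The subharmonic function $\log|b|-q\circ b$ is at most $t$ in $S$, and its upper limit is at most $0$ on the given part of $\partial S$. So $\log|b(\zeta)|\le\frac23t+C'$, by the two-constants theorem. Either $t=a$, or else $t=\log|b(\zeta)|\le3C'$. Thus we can take $C_0=3C'$.
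\end{proof}

\begin{lemma}[Functions without valleys]\label{novalley}
A non-constant entire function without valleys is unbounded on every unbounded connected set. If it is transcendental, then it has infinitely many critical values. A composition of functions without valleys has no valley.
\end{lemma}

\begin{proof}
Suppose that $f$ is bounded on an unbounded connected set. This set lies in a component of $\{|f|<\rho\}$, where we can assume that no critical value has modulus $\rho$. Each boundary curve of the component is closed or tends to $\infty$. If one were closed, then the component would be its interior. So $f$ has a valley. This proves the first statement, and the third follows from it.

Suppose that $f$ has no valley and that all its critical values lie in $D(0,s_0)$, where $s_0>|f(0)|$. For $s>s_0$, let $\Omega_s$ be the component of $\{|f|<s\}$ containing $0$. Then $f:\Omega_s\to D(0,s)$ is proper, and unbranched over $\{s_0\le|w|<s\}$. So $\Omega_s\cap\{|f|<s_0\}$ is connected, and the degree of $f$ on $\Omega_s$ does not depend on $s$. As the domains $\Omega_s$ exhaust $\C$, the function $f$ is a polynomial.
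\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

From now on, $f$ and $g$ are permutable transcendental entire functions. We say that two points $z$ and $z'$ \emph{merge} if $f^n(z)=f^n(z')$ for some $n\in\N$. This is an equivalence relation. Theorem~\ref{main} rests on the following result.

\begin{theorem}[Orbits in a fibre]\label{main1}
Suppose that \textup{(c)} or \textup{(d)} of Theorem~\ref{main} holds. Then each fibre $g^{-1}(w)$ meets only finitely many classes of merging points. Moreover, $z$ is preperiodic under $f$ if and only if $g(z)$ is, and $g(F(f))\subset F(f)$.
\end{theorem}

The first statement is the union of the next two propositions.

\begin{proposition}[No valleys]\label{propA}
If neither $f$ nor $g$ has a valley, then every infinite subset of a fibre of $g$ contains two points that merge.
\end{proposition}

\begin{proposition}[A valley of finite order]\label{propB}
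If $f$ or $g$ has a factor of finite order that has a valley, then every infinite subset of a fibre of $g$ contains two points that merge.
\end{proposition}

To deduce the rest of Theorem~\ref{main1}, suppose that $g(z)=p$ has period $q$ under $f$. The points $f^{qj}(z)$, $j\in\N$, all lie in $g^{-1}(p)$, so two of them merge and $z$ is preperiodic. It follows that $z$ is preperiodic whenever $g(z)$ is, and the converse is clear.

Now suppose that $g(F(f))$ meets $J(f)$. Since $g$ is open, there exists $z\in F(f)$ such that $p=g(z)$ is a repelling periodic point. As $z$ is preperiodic, we can replace it by an iterate and assume that $f^q(z)=z$ for some $q$. Let $d$ be the local degree of $g$ at $z$. Comparing leading terms in $g\circ f^q=f^q\circ g$, we find that
\[
\big((f^q)'(z)\big)^d=(f^q)'(p).
\]
So $z$ is repelling, which is impossible. This proves Theorem~\ref{main1}.

Bounded wandering domains are brought within reach of Theorem~\ref{main1} by one further proposition.

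\begin{proposition}[Bounded wandering domains]\label{propC}
Let $U$ be a bounded fast escaping wandering domain of $f$. If $U$ is multiply connected, or if $g(U)$ meets $J(f)$, then neither $f$ nor $g$ has a valley.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
In cases (c) and (d), Theorem~\ref{main1} and Montel's theorem give $F(f)\subset F(g)$. The hypotheses are symmetric, so $F(f)=F(g)$.

In case (b), either one of the given factors has a valley, and (d) holds, or none does, and (c) holds by Lemma~\ref{novalley}.

In case (a), suppose that $g(U)$ meets $J(f)$ for some Fatou component $U$ of $f$. By Theorem~\ref{known}(c), $U$ is fast escaping, and hence bounded. Thus (c) holds, by Proposition~\ref{propC}, and Theorem~\ref{main1} gives a contradiction. So $g(F(f))\subset F(f)$, and we conclude as before.
\end{proof}

We prove Propositions~\ref{propA} and~\ref{propC} now, and Proposition~\ref{propB} in the next section. Common right factors were used in this problem by Ng \cite{Ng}, and Ritt's theory was carried over to proper maps of discs by Ng and Wang \cite{NW}.

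\begin{proof}[Proof of Proposition~\ref{propA}]
Suppose that $z_0,z_1,\dots$ lie in one fibre of $g$ and that no two of them merge. Choose a disc $\Delta$ so large that $z_0$ and $z_1$ lie in the same component $\Omega_0$ of $g^{-1}(\Delta)$. By Lemma~\ref{novalley}, $\Omega_0$ is bounded, so $g:\Omega_0\to\Delta$ is proper, of degree $d$ say.

Let $D_0$ be a disc that meets $J(f)$ and contains no critical point of $g$. By Lemma~\ref{novalley} and the blowing up property, there exists $n$ such that $f^{n-1}(D_0)$ contains three critical points of $f$ with different critical values. Hence
\begin{equation}\label{three}
f^n|_{D_0}\text{ has at least three critical values.}
\end{equation}

Put $\Psi=g\circ f^n=f^n\circ g$. Take $\rho$ so large that a single component $\Omega$ of $\{|\Psi|<\rho\}$ contains $D_0$, $\Omega_0$ and $z_0,\dots,z_d$, and such that no critical value of $\Psi$ has modulus $\rho$. By Lemma~\ref{novalley}, $\Omega$ is bounded. So $\Omega$, $\Omega_1=f^n(\Omega)$ and $\Omega_2=g(\Omega)$ are Jordan domains, and the maps
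\[
\Omega\xrightarrow{\ f^n\ }\Omega_1\xrightarrow{\ g\ }D(0,\rho),\qquad
\Omega\xrightarrow{\ g\ }\Omega_2\xrightarrow{\ f^n\ }D(0,\rho)
\]
are proper and unbranched near the boundaries.

Each of the three domains covers $D(0,\rho)$ with some degree $e$. Attach the disc $\{|z|\ge\rho^{1/e}\}\cup\{\infty\}$ along its boundary in such a way that the covering map continues as $z^e$. The three domains become subsets of three Riemann spheres, and the maps $\Omega\to\Omega_j$ extend to the attached discs as constant multiples of powers of $z$. We obtain polynomials with $P_1\circ Q_1=P_2\circ Q_2$, where $Q_1$ and $Q_2$ restrict to $f^n:\Omega\to\Omega_1$ and $g:\Omega\to\Omega_2$.

Apply Theorem~\ref{Ritt}. Since $g$ has no critical point in $D_0$, neither has $W$. By \eqref{three}, $\tilde Q_1$ has at least three finite critical values, so it is neither a power nor a Chebyshev polynomial. Hence $\tilde Q_2$ is a power. Thus $W$ is a holomorphic function on $\Omega$ of which $f^n$ is a function, and
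\begin{equation}\label{power}
\sigma\circ g=W^N\quad\text{in }\Omega,
\end{equation}
where $\sigma$ is univalent in $\Omega_2$ and $W^N$ denotes the $N$th power. The numbers $W(z_0),\dots,W(z_d)$ are distinct and have the same $N$th power, so $N\ge d+1$.

If $\sigma$ had no zero in $\Delta$, then by \eqref{power} we would have $W=\sigma^{1/N}\circ g$ in $\Omega_0$ for some holomorphic branch of the root. This would give $W(z_0)=W(z_1)$. So $\sigma$ has a simple zero $v\in\Delta$. By \eqref{power}, the multiplicity of each $v$-point of $g$ in $\Omega_0$ is divisible by $N$. Hence $N\le d$, a contradiction.
\end{proof}

The next proof begins with a partial converse to the inclusion $g^{-1}(A(f))\subset A(f)$ of \cite{BH}.

\begin{proof}[Proof of Proposition~\ref{propC}]
Let $R\ge1$ be so large that $M(r,f)>r$ and $M(r,g)>r$ for $r\ge R$. We claim that
\begin{equation}\label{forward}
g\big(J(f)\cap A_{M(R)}(f)\big)\subset J(f)\cap A_R(f).
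\end{equation}
Let $z\in J(f)\cap A_{M(R)}(f)$, and suppose that $|g(z)|<R$. Then $|g|<R$ in a disc $S$ about $z$, and $S$ contains a periodic point $\zeta_0$ of $f$. With $s_n=M^n(R)$, we have
\[
|g\circ f^n|=|f^n\circ g|\le s_n\le M(s_n,g)\quad\text{in }S,
\]
and $|f^n(\zeta_0)|\le s_n$ for large $n$. By Lemma~\ref{sublevel}(a), $|f^n(z)|=O(s_n)$. This is impossible, since $|f^n(z)|\ge M(s_n,f)$. So $|g(z)|\ge R$. The same argument, applied to $f^n(z)$ and $M^n(R)$, gives $|f^n(g(z))|\ge M^n(R)$. Together with Theorem~\ref{known}(a), this proves \eqref{forward}.

Put $\Lambda_l=g^l(\partial U)$. By Theorem~\ref{RS}, for every large $R$ we have $f^n(\partial U)\subset J(f)\cap A_R(f)$ for all large $n$. So \eqref{forward} shows that $f^n\to\infty$ uniformly on $\Lambda_0\cup\Lambda_1\cup\Lambda_2$.

If $U$ is multiply connected, let $V$ be the union of $U$ and the bounded components of its complement, and let $l=0$. Otherwise let $V=g(U)$ and $l=1$. In both cases $V$ is a bounded domain that meets $J(f)$, and $\partial V\subset\Lambda_l$. Let $\gamma$ be a curve tending to $\infty$. For large $n$, the bounded domain $f^n(V)$ meets $\gamma$, by the blowing up property. So $\gamma$ contains a point $y_n\in\partial f^n(V)\subset f^n(\Lambda_l)$. Then $f(y_n)\in f^{n+1}(\Lambda_l)$ and $g(y_n)\in f^n(\Lambda_{l+1})$, so both sequences tend to $\infty$. Hence $\gamma$ is not a valley of $f$ or of $g$.
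\end{proof}

\section{Proof of Proposition~\ref{propB}}\label{valleys}

Points of a fibre that do not merge give different branches of an inverse function. We show first that, after iteration, these branches are related by approximate rotations of a large annulus. We then show that a valley of a function of finite order leaves room for only boundedly many such rotations.

The first lemma is a result of Wiman--Valiron type. Its proof starts from the convexity of the maximum modulus, as in \cite{BeRS}. The common composite then gives an error term much smaller than the usual one.

\begin{lemma}[Approximate rotations]\label{WV}
Let $G$ be a non-constant entire function, and fix $m\in\N$ and $0<r_1<r_2<1$. Consider a sequence of tuples $(B_0,\dots,B_m)$ of holomorphic functions in $\D$ with $G\circ B_0=\dots=G\circ B_m$. Put $\mu(t)=\log\max_jM(e^t,B_j)$ and $t_i=\log r_i$, and suppose that
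\[
\mu(t_2)\to\infty\quad\text{and}\quad\mu(t_2)\ge16\mu(t_1)
\]
along the sequence. Then there are numbers $H\to\infty$ such that, for all $x\in[H/2,H]$ outside a set of measure $o(H)$, the following holds. There exist a non-constant holomorphic map $\alpha:D(0,100)\to\D$, holomorphic functions $\ell_j$ and real numbers $\theta_j$ such that
\begin{equation}\label{rot}
B_j\circ\alpha=\exp\ell_j\quad\text{and}\quad|\ell_j(\zeta)-x-\zeta-i\theta_j|\le H^{-5},\quad\text{for }|\zeta|<100.
\end{equation}
\end{lemma}

\begin{proof}
Throughout, we consider only terms far along the sequence. The function $\mu$ is convex and non-decreasing; let $\mu'$ be its right derivative. There exists $t^*\in[t_2,t_2/2]$ with $\mu'(t^*)\le\mu(t^*)^2$, since otherwise integration gives $1/\mu(t_2)\ge|t_2|/2$. Put
\[
H=\mu(t^*)/2,\qquad K=H^{1/4},\qquad \delta=H^{-1/4}.
\]
Then $\mu(t_1)\le H/8$. For $x\in[H/4,2H]$, define $t(x)$ by $\mu(t(x))=x$, and put $\nu(x)=\mu'(t(x))$. The function $\nu$ is non-decreasing and $1\le\nu\le4H^2$. Therefore
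\[
\int_{H/2}^H\log\frac{\nu(x+K)}{\nu(x-K)}\,dx\le2K\log(4H^2),
\]
so $\nu(x+K)\le(1+H^{-1/2})\nu(x-K)$ outside a set of measure $O(H^{3/4}\log H)$. Fix $x$ outside this set. Then
\begin{equation}\label{linear}
\mu\big(t(x)+\xi/\nu(x)\big)\le x+\xi+\delta,\quad\text{for }-K/2\le\xi\le K/2.
\end{equation}

After relabelling, there is a point $w_0$ with $|w_0|=e^{t(x)}$ and $|B_0(w_0)|=e^x$. By \eqref{linear}, the functions
\[
\beta_j(\zeta)=e^{-x-\zeta}B_j\big(w_0e^{\zeta/\nu(x)}\big)
\]
satisfy $|\beta_j|\le e^\delta$ in $D(0,K/2)$. If $|\beta_j|\ge1-O(\delta)$ at some point of $D(0,4)$, then
\begin{equation}\label{beta}
\beta_j=e^{i\theta_j}+O(\delta)\quad\text{in }D(0,K/4),
\end{equation}
for some real $\theta_j$. To see this, take $\theta_j$ to be the argument of $\beta_j$ at that point, and apply the Harnack and Borel--Carath\'eodory inequalities to $e^\delta-e^{-i\theta_j}\beta_j$, which has non-negative real part.

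In particular, \eqref{beta} holds for $j=0$. Call $y$ a \emph{maximum point} if $|G(y)|=M(|y|,G)$. By the maximum principle,
\begin{equation}\label{maxpt}
|B_j|\ge|B_i|\quad\text{wherever the value of $B_i$ is a maximum point.}
\end{equation}
By Rouch\'e's theorem, $B_0(w_0e^{\zeta/\nu(x)})$ is a maximum point of modulus $e^x$ for some $\zeta$ with $|\zeta|<4$ and $\re\zeta=O(\delta)$. At this point $|\beta_j|\ge1-O(\delta)$, by \eqref{maxpt}. So \eqref{beta} holds for all $j$.

We now make a holomorphic change of variable of the form $\zeta+O(\delta)$ so that $\beta_0$ becomes constant. This gives $\alpha$ and $\ell_j$ on $D(0,K/5)$ with $B_j\circ\alpha=\exp\ell_j$ and
\[
\ell_0(\zeta)=x+\zeta+i\theta_0,\qquad\ell_j(\zeta)=x+\zeta+i\theta_j+O(\delta).
\]
The harmonic function $v=\re(\ell_j-\ell_0)$ satisfies $|v|\le1$. Each disc of radius $4$ in $D(0,K/5)$ contains a point at which $\exp\ell_0$ is a maximum point, and one at which $\exp\ell_j$ is. By \eqref{maxpt}, $v\ge0$ at the first and $v\le0$ at the second, so $v$ has a zero in the disc. Since $|\nabla v(\zeta)|\le\frac18\sup_{D(\zeta,16)}|v|$, it follows that
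\[
\sup_{D(0,r)}|v|\le\tfrac12\sup_{D(0,r+20)}|v|,\quad\text{for }r+20\le K/5.
\]
Hence $|v|\le2^{-K/200}$ in $D(0,200)$. After adjusting $\theta_j$, we obtain \eqref{rot} from the Borel--Carath\'eodory inequality.
\end{proof}

Next we put Lemma~\ref{sublevel}(b) into a form that can be iterated. Let $P$ be a non-constant entire function and let $\Psi$ be non-constant and holomorphic. Define the continuous function
\[
u(\zeta)=\min\{t\ge0:|\Psi(\zeta)|\le M(e^t,P)\}.
\]
If $\Psi=P\circ b$, then $u\le\log^+|b|$. So, if $b$ is holomorphic near the closure of a bounded domain $S$, if $\Psi=P\circ b$ there, and if $|b|\le1$ on a subset of $\partial S$ of harmonic measure at least $1/3$ at $\zeta$, then
\begin{equation}\label{contract}
u(\zeta)\le\log^+|b(\zeta)|\le\tfrac23\sup_Su+C_0.
\end{equation}
The point is that $u$ does not depend on $b$, so $b$ can be changed from one step to the next.

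\begin{lemma}[Neighbouring valleys]\label{neighbours}
Let $P$ be a non-constant entire function. There exist $N\in\N$ and $c,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, and let $b_0,\dots,b_m$ be distinct non-constant holomorphic functions in $D(0,10)$ such that
\[
P\circ b_0=\dots=P\circ b_m\quad\text{and}\quad\log|b_0|\le e^{c/\eps}.
\]
Suppose that there are curves $\gamma_j:[0,1]\to D(0,10)$ such that $\gamma_0(0)=0$, $|\gamma_0(1)|\ge2$ and
\[
|b_j(\gamma_j(t))|\le1,\quad|\gamma_j(t)-\gamma_0(t)|\le\eps,\quad\text{for all $j$ and $t$}.
\]
Then $m<N$.
\end{lemma}

\begin{proof}
Define $u$ using $\Psi=P\circ b_0$. After shortening the curves and rotating, we can assume that $\gamma_0$ lies in the square $|\re\zeta|,|\im\zeta|\le1$ and ends on its right side. Put
\[
Q=\{\zeta:|\re\zeta-\tfrac12|<\tfrac25,\ |\im\zeta|<2\},\qquad Q'=\{\zeta\in Q:|\re\zeta-\tfrac12|<\tfrac15\}.
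\]
Close up $\gamma_0$ by the polygonal path from $\gamma_0(1)$ to $0$ through $\gamma_0(1)+2$, $3-3i$, $-2-3i$ and $-2$. Close up $\gamma_j$ by the same path and two segments of length at most $\eps$. The added pieces avoid $Q$. For $\zeta\in Q\setminus\gamma_j$, let $i_j(\zeta)\in\{0,1\}$ be the parity of the winding number of the $j$th closed curve about $\zeta$. Then $i_j=0$ near the top of $Q$ and $i_j=1$ near the bottom. By a linear homotopy, $i_j=i_0$ at points whose distance from $\gamma_0$ exceeds $\eps$.

We first bound $u$ between the curves, that is, on the open set
\[
S_j=\{\zeta\in Q\setminus(\gamma_0\cup\gamma_j):i_j(\zeta)\ne i_0(\zeta)\}.
\]
This set lies within $\eps$ of $\gamma_0$, and $Q\cap\partial S_j\subset\gamma_0\cup\gamma_j$. Suppose that $\zeta\in S_j$ and that $D(\zeta,\kappa\eps)$ has closure in $Q$. Let $S$ be the component of $S_j\cap D(\zeta,\kappa\eps)$ containing $\zeta$. By Beurling's estimate, one of $\gamma_0$ and $\gamma_j$ has harmonic measure at least $1/3$ in $S$ at $\zeta$. So \eqref{contract}, with $b=b_0$ or $b=b_j$, gives
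\[
u(\zeta)\le\tfrac23\sup\{u(\zeta'):\zeta'\in S_j\cap D(\zeta,\kappa\eps)\}+C_0.
\]
Starting in $Q'$, we can iterate this inequality $n=\lfloor1/(10\kappa\eps)\rfloor$ times. If $c$ and $\eps_0$ are small enough, we obtain
\begin{equation}\label{between}
u\le(2/3)^ne^{c/\eps}+3C_0<C_1:=3C_0+1\quad\text{on }S_j\cap Q'.
\end{equation}
Also $u=0$ on each $\gamma_j$.

Next we find a point at which all the $b_j$ are small. Let $\mathcal N$ be the interior of a finite union of closed squares of a grid, chosen to contain all points within $\eps$ of $\gamma_0$ and to lie within $2\eps$ of $\gamma_0$. Put
\[
O=\{\zeta\in Q'\cap\mathcal N:u(\zeta)<C_1\}.
\]
By \eqref{between}, at each point of $Q'\setminus O$ all the $i_j$ are defined and have a common value. We call this value the \emph{type} of the point; it is locally constant on $Q'\setminus O$. For $\zeta\in Q'$ and $i\in\{0,1\}$, let $p_i(\zeta)$ be the probability that a Brownian path from $\zeta$ first meets $\C\setminus O$ at a point of $Q'$ of type $i$. Each point of $Q'\setminus O$ lies on an arc disjoint from $O$: either a segment outside $\mathcal N$, or an arc along which $|\Psi|$ increases. Such points are regular, so $p_0$ and $p_1$ are continuous on $Q'$. On the line $\re\zeta=1/2$, the function $p_0-p_1$ equals $1$ near the top of $Q'$ and $-1$ near the bottom. So this line contains a point $\zeta^*\in O$ with $p_0(\zeta^*)=p_1(\zeta^*)\le1/2$.

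Suppose that $\zeta^*\notin\gamma_j$. A path from $\zeta^*$ that leaves $O$ without meeting $\gamma_j$ does so either at a point of type $i_j(\zeta^*)$ or on a vertical side of $Q'$. The first event has probability at most $1/2$. The second has probability at most $1/10$, by Beurling's estimate, because $\zeta^*$ is within $3\eps$ of $\gamma_j$. So $\gamma_j$ has harmonic measure at least $2/5$ in $O\setminus\gamma_j$ at $\zeta^*$, and \eqref{contract} gives
\[
\log|b_j(\zeta^*)|\le C_1+C_0.
\]
This is also true if $\zeta^*\in\gamma_j$.

Hence, at a suitable point near $\zeta^*$, the values of $b_0,\dots,b_m$ are distinct points of the disc $D(0,e^{C_1+C_0+1})$ with the same image under $P$. So we can take $N$ to be the maximum valence of $P$ in this disc.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propB}]
Let $h$ be whichever of $f$ and $g$ has the given factor. Write $h=h_2\circ k\circ h_1$, where $k$ has order less than $\rho<\infty$ and has a valley $\gamma$. By rescaling $k$ and $h_2$, we can assume that $|k|\le1$ on $\gamma$. Put
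\[
P=g\circ h_2,\qquad G=P\circ k,\qquad T(x)=\log M(e^x,k).
\]
Then $T(x)\to\infty$, and $T(x)\le e^{\rho x}$ for large $x$. Let $N$ be given by Lemma~\ref{neighbours} for $P$. Choose $\theta_*\in(0,1/(2\kappa))$ so small that
\begin{equation}\label{theta}
(2/3)^{n_*}e^{12\rho}\le\tfrac12,\quad\text{where }n_*=\lfloor1/(2\kappa\theta_*)\rfloor,
\end{equation}
and put $m=N\lceil2\pi/\theta_*\rceil$. We suppose that no two of the points $z_0,\dots,z_m\in g^{-1}(w)$ merge, and derive a contradiction.

\medskip\noindent\emph{Step 1: construction of the functions $B_j$.}
On a small disc with $w$ on its boundary, there are branches $\chi_j$ of $g^{-1}$ that tend to $z_j$ at $w$. For each $n$, the functions $f^n\circ\chi_j$ are distinct, since their limits at $w$ are. On a suitable smaller disc $D$ there are bounded holomorphic functions $\phi_j$ with $h\circ\phi_j=\chi_j$. They are branches of the inverse of $g\circ h=G\circ h_1$, which is a transcendental entire function that commutes with $f$. By Theorem~\ref{known}(b) and P\'olya's inequality, there exist $L$ and $R$ such that
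\begin{equation}\label{growth}
M(r)>r,\quad M(r,h_1)\le M^L(r)\quad\text{and}\quad M(r,G)\le M^L(r),\quad\text{for }r\ge R.
\end{equation}
We take $R$ so large that $D$ and all the sets $\phi_j(D)$ lie in $D(0,R)$.

Let $R'=M^{2L+1}(R)$, and let $X$ be a component of $A_{R'}(f)$. By Theorem~\ref{RS}, $X$ is unbounded. Choose $w'\in D$ such that $X$ is not contained in a line through $w'$. The rays from $w'$ that meet $X$ then fill an angle. By the Gross star theorem, all the $\phi_j$ can be continued along a segment from $w'$ to some $w''\in X$, and hence to a bounded convex neighbourhood $V$ of this segment. On $V$, define
\[
B_j=h_1\circ f^n\circ\phi_j,\qquad 0\le j\le m.
\]
Since $f$ commutes with $g$ and $h$, we have $G\circ B_j=f^n$ for all $j$. Also $h_2\circ k\circ B_j=f^n\circ\chi_j$ near $w'$, so
\begin{equation}\label{distinct}
\text{the functions }k\circ B_0,\dots,k\circ B_m\text{ are distinct.}
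\end{equation}
Put $s_n=M^{n+L}(R)$. By \eqref{growth}, $|B_j|\le s_n$ on $V\cap D$. On the other hand,
\[
|G(B_0(w''))|=|f^n(w'')|\ge M^n(R')=M^L(M(s_n)),
\]
so $|B_0(w'')|\ge M(s_n)$, by \eqref{growth} again. Now $\log M(s_n)/\log s_n\to\infty$. So, if we identify $V$ with $\D$ by a conformal map taking $w'$ to $0$, then Lemma~\ref{WV} applies as $n\to\infty$.

\medskip\noindent\emph{Step 2: choice of an annulus.}
Let $n$ be large and let $H$ be given by Lemma~\ref{WV}. Since
\[
\int_{H/2}^H\log\frac{T(x+2)}{T(x)}\,dx\le2\log T(H+2)\le3\rho H,
\]
we have
\begin{equation}\label{doubling}
T(x+2)\le e^{12\rho}\,T(x)
\end{equation}
on a subset of $[H/2,H]$ of measure at least $H/4$. Fix $x\in[H/2,H]$ for which both \eqref{rot} and \eqref{doubling} hold. By \eqref{rot}, each $\ell_j$ is univalent in $D(0,99)$.

We are free to add multiples of $2\pi i$ to the $\ell_j$. By the choice of $m$, we can therefore assume, after relabelling, that $\theta_0,\dots,\theta_N$ lie in an interval of length $\theta_*$. There are two cases.

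\medskip\noindent\emph{Step 3: the case where $|\theta_i-\theta_j|\le H^{-2}$ for all $i,j\le N$.}
The valley $\gamma$ crosses the circle $|y|=e^x$. So there is a curve $\lambda:[0,1]\to\C$, a logarithm of an arc of $\gamma$, such that
\[
|\lambda(0)-x-i\theta_0|\le\pi\quad\text{and}\quad|\lambda(t)-\lambda(0)|\le3=|\lambda(1)-\lambda(0)|.
\]
For $j\le N$, put $b_j=k\circ\exp\ell_j$ and $\gamma_j=\ell_j^{-1}\circ\lambda$. The $b_j$ are distinct, by \eqref{distinct}, and $P\circ b_j$ does not depend on $j$. Also $|b_j|\le1$ on $\gamma_j$, and $|\gamma_j-\gamma_0|\le\eps:=2H^{-2}$, by \eqref{rot}. Finally, in $D(\gamma_0(0),10)$ we have
\[
\log|b_0|\le T(x+16)\le e^{2\rho H}\le e^{c/\eps}.
\]
After a translation of the variable, these $N+1$ functions contradict Lemma~\ref{neighbours}.

\medskip\noindent\emph{Step 4: the case where $\theta=\theta_i-\theta_j$ satisfies $H^{-2}<\theta\le\theta_*$ for some $i,j$.}
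Put $\Psi=G\circ\exp$, and define $u$ using $\Psi$ and $P$. Then $u$ has period $2\pi i$, and $u(\zeta)\le T(\re\zeta)$ if $\re\zeta$ is large. Let $\zeta_1=x+i\theta_j$ and $\psi=\ell_i\circ\ell_j^{-1}$. In $D(\zeta_1,90)$ we have
\[
\Psi\circ\psi=\Psi\quad\text{and}\quad|\psi(\zeta)-\zeta-i\theta|\le2H^{-5}.
\]
So, for $0\le l\le2\pi/\theta$, the iterate $\psi^l$ is defined in $D(\zeta_1,50)$ and satisfies
\[
|\psi^l(\zeta)-\zeta-il\theta|\le4\pi H^{-3}<\theta/2
\]
there. In particular, it is univalent in $D(\zeta_1,40)$.

Let $|\re\zeta-x|\le2$ and $|\im(\zeta-\zeta_1)|\le\pi$. There exists $t\in[0,2\pi)$ with $e^{\zeta+it}\in\gamma$. Put $l=\lfloor t/\theta\rfloor$ and $b=k\circ\exp\circ\,\psi^l$, so that $P\circ b=\Psi$. Take a logarithm of an arc of $\gamma$ that runs from $\zeta+it$ to the boundary of $D(\zeta+it,3)$, and pull it back under $\psi^l$. This gives a curve on which $|b|\le1$, which passes within $2\theta$ of $\zeta$, and which leaves $D(\zeta,1)$. By Beurling's estimate and \eqref{contract},
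\[
u(\zeta)\le\tfrac23\sup_{D(\zeta,2\kappa\theta)}u+C_0 ,
\]
the inequality being trivial if $\zeta$ lies on the curve. By periodicity, it holds whenever $|\re\zeta-x|\le2$. Iterating it $n_*$ times, and using \eqref{theta} and \eqref{doubling}, we obtain
\[
u(\zeta)\le(2/3)^{n_*}T(x+2)+3C_0\le a:=\tfrac12T(x)+3C_0,\quad\text{for }|\re\zeta-x|<1.
\]
Each point of the line $\re\zeta=x$ is within $\pi$ of a point of that line at which $|k\circ\exp|\le1$. So Lemma~\ref{sublevel}(a), applied to $k\circ\exp$ in the strip $|\re\zeta-x|<1$, gives
\[
T(x)\le a+O(1)=\tfrac12T(x)+O(1).
\]
This is impossible for large $n$, since $x\ge H/2\to\infty$. The proof of Proposition~\ref{propB} is complete.
\end{proof}

Benini, Rippon and Stallard \cite{BRS} showed that if $f$ has a multiply connected wandering domain, then $f$ and $g$ share infinitely many Fatou components, and they suggested that the Julia sets should then be equal. This is indeed so.

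\begin{corollary}[Multiply connected wandering domains]
Let $f$ and $g$ be permutable transcendental entire functions. If $f$ has a multiply connected wandering domain, then $J(f)=J(g)$.
\end{corollary}

\begin{proof}
Such a domain is bounded \cite{Ba84} and fast escaping \cite{RS05}. So Proposition~\ref{propC} and Theorem~\ref{main}(c) apply.
\end{proof}

Our results leave the following case of Baker's question open. If $J(f)\ne J(g)$, then one of the two functions has an unbounded fast escaping wandering domain, one of them has a valley, and every factor of $f$ or $g$ that has a valley is of infinite order. Finite order was used only in Steps 2--4 above. A proof of Proposition~\ref{propB} without this hypothesis would, together with Proposition~\ref{propA}, give the full conjecture.

\end{document}
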